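\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\PP}{\mathbf P}
\newcommand{\D}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\Mb}{\overline M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fin}{f^{\mathrm{in}}}
\newcommand{\fout}{f^{\mathrm{out}}}
\DeclareMathOperator{\inp}{in}
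\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Admissibility and rectification of chiral algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a homotopy chiral algebra on an affine curve with a coordinate, or a homotopy vertex algebra, is equivalent to a strict one.
Once conformal weights are bounded from below, both kinds of algebras are governed by colored operads and form model categories.
We identify the homology of the larger operad with the cohomology of line bundles on $\Mb_{0,n+1}$.
It follows that the two model categories are Quillen equivalent if the bound is zero or, more generally, a quadratic function of a charge.
Without a bound, rectification fails.
The algebras that can be rectified are exactly those equivalent to one satisfying a quantitative form of Dong's lemma.
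\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper compares two homotopy theories of vertex algebras and chiral algebras, one strict and one coherent.
A vertex algebra is a vector space $V$ with a vacuum vector, a translation operator $\partial$, and products $u_{(m)}v$ indexed by $m\in\Z$, which vanish once $m$ exceeds a bound depending on $u$ and $v$.
The products can be collected into one bracket that takes a rational function as an extra argument:
$$\ell_2\bigl(u,v;(z_1-z_2)^m\bigr)=u_{(m)}v.$$
Apart from the axioms for the vacuum and for $\partial$, the definition then says that $\ell_2$ is antisymmetric and satisfies the Jacobi identity.
The chiral algebras of Beilinson and Drinfeld \cite{BD} are defined in the same way, with $V$ replaced by a D-module on a curve.

If $V$ is a chain complex, one can impose the Jacobi identity only up to coherent homotopies $\ell_3,\ell_4,\ldots$.
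This gives the notion of a homotopy chiral algebra, or homotopy vertex algebra.
For ordinary Lie algebras in characteristic zero the analogous step produces nothing new: dg Lie algebras form a model category, and every $L_\infty$-algebra is quasi-isomorphic to one of them.
The proofs of both facts use free algebras.
There is no free vertex algebra, because the vanishing of $u_{(m)}v$ for large $m$ is not an identity.

Beilinson and Drinfeld form a homotopy category by inverting the quasi-isomorphisms of dg chiral algebras, and they leave the construction of a homotopy theory in the style of Quillen as a problem (see \cite[3.3.13]{BD} and the introduction of \cite{FG}).
Francis and Gaitsgory \cite{FG} obtained a homotopy theory by working with coherent objects from the outset.
To our knowledge it has remained open whether the strict objects account for the coherent ones.
Our first theorem shows that they do under the usual positivity assumption on conformal weights.
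The ground field has characteristic zero throughout.

\begin{theorem}\label{intro-positive}
(See Theorem \ref{admissible} and Corollary \ref{quadratic}.)
Consider dg vertex algebras and homotopy vertex algebras graded by nonnegative integral conformal weights.
Both categories have model structures in which the weak equivalences are the quasi-isomorphisms and the fibrations are the surjections.
The inclusion of the first category into the second is the right adjoint of a Quillen equivalence.

The same holds for algebras with a further grading by a charge $\gamma$, whose weights in charge $\gamma$ are bounded below by a fixed quadratic function $q(\gamma)$.
\end{theorem}

The first part covers the Heisenberg, Virasoro, and affine vertex algebras.
The second includes the vertex algebra of any even lattice, definite or not.

The method is that of Pavlov and Scholbach \cite{PS}.
One encodes a structure by a \emph{colored} operad.
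The model structure then comes from a property of the ambient category, and rectification is equivalent to a flatness condition on a map of operads, which is tested one arity at a time.
Here the colors are the conformal weights, and the lower bound is what turns the axioms into finite identities.
The test turns out to be a problem in algebraic geometry.
For nonnegative weights we show that the operations with input weights $\Delta_1,\ldots,\Delta_n$ and output weight $\Delta_0$, taken modulo $\partial$, form a complex whose $j$th homology is dual to
$$H^j\bigl(\Mb_{0,n+1},\,L_0^{\Delta_0}\otimes\cdots\otimes L_n^{\Delta_n}\bigr),$$
where the $L_i$ are the cotangent line bundles.
These groups vanish for $j>0$ by a theorem of Pandharipande \cite{Pa}.

Without a bound on the weights, the answer to the question is negative.
We call two algebras equivalent if they are joined by a zigzag of $L_\infty$-quasi-isomorphisms.

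\begin{theorem}\label{intro-negative}
(See Theorem \ref{counterexample}.)
On every nonempty smooth affine curve with an \'etale coordinate there is a homotopy chiral algebra that is not equivalent to a dg chiral algebra.
There is also a homotopy vertex algebra, with finite-dimensional weight spaces, that is not equivalent to a dg vertex algebra.
\end{theorem}

The obstruction comes from Dong's lemma.
In a strict algebra, bounds for the products of pairs of elements give a bound for all their iterated products, and this bound grows quadratically with the number of factors.
Higher brackets need not obey it.
We call an algebra \emph{uniformly local} if they do (Definition \ref{uniform}).
This is the only obstruction, and no grading is needed to state the result.

\begin{theorem}\label{intro-criterion}
(See Theorem \ref{criterion}.)
A homotopy vertex algebra, or a homotopy chiral algebra on a curve as above, is equivalent to a strict one if and only if it is equivalent to a uniformly local one.
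In particular, every homotopy vertex algebra graded by weights that are bounded below is equivalent to a dg vertex algebra.
\end{theorem}

Several ingredients have earlier sources.
Admissibility and rectification for operads in chain complexes of characteristic zero go back to Hinich \cite{Hi}.
Hortsch, Kriz, and Pultr \cite{HKP} described strict graded vertex algebras by means of a cooperad of correlation functions.
Bakalov, De Sole, Heluani, and Kac \cite{BDHK} put the chiral operations into explicit algebraic form, and homotopy chiral algebras in the sense used here were studied by Malikov and Schechtman \cite{MS}.
Roitman \cite{Ro} determined the free vertex algebras with prescribed locality bounds, including the quadratic estimate mentioned above.
Their Koszul duals were studied by Dotsenko and Mozgovoy \cite{DM}.
The relation between cobar complexes and the strata of $\Mb_{0,n+1}$ is due to Ginzburg and Kapranov \cite{GK} and Getzler \cite{Ge}; we use a version for coherent sheaves.
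None of these works, as far as we know, decides whether higher chiral brackets can be removed.

Two things are not done here.
We treat curves with a coordinate, which is the local situation on any smooth curve, and do not glue the results.
We also work with the explicit $L_\infty$ model, and do not carry out its comparison with the $\infty$-categorical definition of \cite{FG}.

In \S\ref{s-operations} we recall chiral operations.
In \S\ref{s-admissible} we introduce the colored operads and obtain the model structures.
We describe the operads by trees in \S\ref{s-free} and compute their homology in \S\ref{s-homology}.
Rectification is proved in \S\ref{s-rectification}, and the counterexample is constructed in \S\ref{s-failure}.
The applications in \S\ref{s-applications} include Theorem \ref{intro-criterion}.

\section{Chiral operations}\label{s-operations}

In this section we write the chiral pseudo-tensor structure of \cite[\S3.1]{BD} in coordinates and define the algebras to be compared.

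Let $k$ be a field of characteristic zero.
Unadorned tensor products are over $k$.
Complexes are unbounded and homologically graded, and the Koszul sign rule is in force.
Let $\Lambda$ be a nonzero commutative $k$-algebra with a derivation $g\mapsto g'$.
Let $\D$ be the algebra generated by $\Lambda$ and $\partial$, subject to $\partial g=g\partial+g'$.
By a \emph{module} we mean a left $\D$-module.
The case $\Lambda=k$ gives vertex algebras.
The case $\Lambda=\cO(X)$ and $g'=dg/dz$, where $X$ is a smooth affine curve with an \'etale coordinate $z$, gives chiral algebras on $X$.

For a nonempty finite set $I$, let $R_I=k[z_i-z_j\mid i,j\in I]$, and let $R_I^\star$ be its localization at all $z_i-z_j$ with $i\ne j$.
Both rings are graded by degree.

\begin{definition}\label{operation}
Fix a base point $o\in I$.
For a module $W$, let $H_I(W)$ be the space of linear maps $\phi\colon R_I^\star\to W$ with the following \emph{vanishing property}: for each $f$, we have $\phi(hf)=0$ for all homogeneous $h\in R_I$ of sufficiently large degree.
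The formulas
\begin{align*}
(g_i\phi)(f)&=\sum_{m\ge0}\frac{g^{(m)}}{m!}\,\phi\bigl((z_i-z_o)^mf\bigr)&&(g\in\Lambda),\\
(\partial_i\phi)(f)&=-\phi(\partial f/\partial z_i)&&(i\ne o),\\
(\partial_o\phi)(f)&=\partial\bigl(\phi(f)\bigr)-\phi(\partial f/\partial z_o)
\end{align*}
define commuting actions of $\D$ on $H_I(W)$, one for each $i\in I$.
A \emph{chiral operation} from modules $(V_i)_{i\in I}$ to $W$, based at $o$, is a $\D^{\otimes I}$-linear map $\alpha\colon\bigotimes_iV_i\to H_I(W)$.
We write $\alpha(v;f)$ for $\alpha(v)(f)$.
\end{definition}

Operations with different base points are identified by the rule
\begin{equation}\label{rebase}
\alpha^{o'}(v;f)=\sum_{m\ge0}\frac{\partial^m}{m!}\,\alpha^{o}\bigl(v;(z_o-z_{o'})^mf\bigr).
\end{equation}
This defines the action of the symmetric groups.
If $I$ is ordered, we always take its maximum as the base point.

For $s\in S\subset I$, put $I/S=(I\setminus S)\cup\{s\}$.
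Every $f\in R_I^\star$ has an \emph{expansion} $\sum\fout\otimes\fin$ with $\fout\in R^\star_{I/S}$ and $\fin\in R_S^\star$.
It is obtained by writing $z_i=z_s+(z_i-z_s)$ for $i\in S$ and expanding each $(z_i-z_j)^{-1}$ with $i\in S$, $j\notin S$ in powers of $z_i-z_s$.
Let $\beta$ have inputs $S$ and base point $s$, and let $\alpha$ have inputs $I/S$ and base point $o$.
Their composite, based at $o$, is
\begin{equation}\label{compose}
(\alpha\circ\beta)(v;f)=\sum\alpha\bigl(\beta(v_S;\fin),v_{I\setminus S};\fout\bigr).
\end{equation}
The sum is finite by the vanishing property of $\beta$.

For $\Lambda=k$ these formulas describe the multicategory of \cite[\S6]{BDHK}.
Up to the sign of the $z_i$, the operations used there are the generating functions $\alpha(v;e^{\sum\lambda_i(z_i-z_o)}f)$.
For general $\Lambda$, Taylor's formula shows that chiral operations are stable under \eqref{rebase} and \eqref{compose}.
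They therefore form a submulticategory of the one obtained by forgetting $\Lambda$.

For $\Lambda=\cO(X)$, use $dz$ to identify left and right D-modules.
The direct image $\diag_*W$ along the diagonal of $X^I$ is then the space of linear maps $R_I\to W$ that vanish in large degrees, and $H_I(W)=\Hom_{R_I}(R_I^\star,\diag_*W)$.
Hence chiral operations are the maps $j_*j^*\boxtimes_iV_i\to\diag_*W$ of \cite{BD}, where $j$ is the inclusion of the configuration space.
Formula \eqref{compose} says that functions act on a module supported on a diagonal through their Taylor expansions.

\begin{definition}
A \emph{nonunital homotopy chiral algebra} is a complex $V$ of modules with antisymmetric chiral operations $\ell_n$ of degree $n-2$, for $n\ge2$, satisfying the identities of an $L_\infty$-algebra.
Equivalently, the suspension $A$ of $V$ carries symmetric operations $m_n$ of degree $-1$, with $m_1$ the differential, such that for all $I$
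\begin{equation}\label{linfty}
\sum_{\emptyset\ne S\subset I}m_{I/S}\circ m_S=0.
\end{equation}
A \emph{homotopy chiral algebra} has in addition a cycle $\one$ of degree $0$ such that $\partial\one=0$,
$$\ell_2(\one,v;f)=(\Res_{z_1=z_2}f\,dz_1)\,v,\qquad\text{and}\qquad\ell_n(\one,\ldots)=0\quad(n\ge3).$$
An algebra is \emph{strict} if $\ell_n=0$ for $n\ge3$.
Morphisms are chain maps of modules that commute with all $\ell_n$ and preserve $\one$.
For $\Lambda=k$ we speak of \emph{homotopy vertex algebras}.
\end{definition}

Strict algebras are the dg chiral algebras of \cite{BD}.
For $\Lambda=k$, the Jacobi identity is the Borcherds identity, so they are dg vertex algebras.

An \emph{$L_\infty$-morphism} is a family of symmetric chiral operations $F_n$ of degree $0$ between the suspensions, satisfying the usual identities.
It is an $L_\infty$-quasi-isomorphism if $F_1$ is a quasi-isomorphism.
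Two algebras are \emph{equivalent} if they are joined by a zigzag of such maps, with no condition on units.
Our negative result uses this weak notion.
The positive results produce zigzags of morphisms.

\begin{lemma}\label{unit}
If $V$ is a nonunital homotopy chiral algebra, then $V^+=\Lambda\one\oplus V$ has a unique structure of a homotopy chiral algebra with unit $\one$ and subalgebra $V$.
The functor $V\mapsto V^+$ is left adjoint to the forgetful functor.
\end{lemma}

\begin{proof}
The unit axioms and antisymmetry prescribe all operations having an input in $\Lambda\one=\D/\D\partial$.
They are well defined because a derivative has no residue.
It remains to check \eqref{linfty} when one input, numbered $0$, equals $\one$.
The identity then reads
$$\ell_2\bigl(\one,\ell_n(v_1,\ldots,v_n)\bigr)=\sum_{i=1}^n\ell_n\bigl(v_1,\ldots,\ell_2(\one,v_i),\ldots,v_n\bigr).$$
By \eqref{compose}, the values of the two sides on $f$ are $\ell_n(v;-\Res_{z_0=\infty}f\,dz_0)$ and $\ell_n(v;\sum_i\Res_{z_0=z_i}f\,dz_0)$.
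They agree by the residue theorem.
The adjunction follows because all operations involving $\one$ are prescribed.
\end{proof}

\section{Admissibility}\label{s-admissible}

In this section we impose a lower bound on conformal weights, which makes both kinds of algebras into algebras over colored operads.

\begin{definition}\label{bound}
A \emph{weight bound} consists of a commutative monoid $\Gamma$ of \emph{charges} and a function $q\colon\Gamma\to\Z$ with $q(0)\le0$.
Its set of \emph{colors} is
$$C=\{(\gamma,\Delta)\in\Gamma\times\Z\mid\Delta\ge q(\gamma)\}.$$
We assume that $\Lambda$ is graded by $\Gamma\times\Z$, that the derivation has degree $(0,1)$, and that $C$ is stable under adding degrees of nonzero homogeneous elements of $\Lambda$.
This is automatic for $\Lambda=k$.

A module is \emph{$q$-bounded} if it is a graded $\D$-module concentrated in the colors $C$.
An operation $\alpha$ is \emph{homogeneous} if, for inputs of colors $(\gamma_i,\Delta_i)$ and homogeneous $f$, the element $\alpha(v;f)$ has color
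$$\Bigl(\sum\gamma_i,\ \sum\Delta_i-\deg f-|I|+1\Bigr).$$
A \emph{$q$-bounded algebra} is a complex of $q$-bounded modules with homogeneous operations $\ell_n$ and a unit of color $(0,0)$.
Morphisms preserve the colors.
\end{definition}

The basic case is $\Gamma=0$, $q=0$, $\Lambda=k$.
For homogeneous operations between $q$-bounded modules, the vanishing property is automatic.

\begin{proposition}
The $q$-bounded homotopy chiral algebras are the algebras over a $C$-colored symmetric operad $\cP_\infty$ in chain complexes.
The strict ones are the algebras over a quotient $\pi\colon\cP_\infty\to\cP$.
\end{proposition}

\begin{proof}
Take as generators the unit, $\partial$, the homogeneous elements of $\Lambda$, and the operations $\ell_n(-;f)$ for homogeneous $f$, for every choice of input colors whose output color lies in $C$.
All axioms are multilinear.
The sums in Definition \ref{operation}, \eqref{rebase}, and \eqref{compose} become finite when the terms involving a color outside $C$ are omitted, and the remaining terms depend only on $f$ and the input colors.
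Let $\cP_\infty$ be the free dg operad on these generators modulo the dg ideal generated by the axioms.
To obtain $\cP$, add the relations $\ell_n=0$ for $n\ge3$.
\end{proof}

\begin{theorem}\label{admissible}
For every weight bound, the categories of $q$-bounded homotopy chiral algebras and of strict $q$-bounded algebras have model structures whose weak equivalences are the quasi-isomorphisms and whose fibrations are the surjections.
The inclusion $\pi^*$ of the strict algebras has a left Quillen adjoint $\pi_*$.
\end{theorem}

\begin{proof}
The model category of chain complexes over $k$ is combinatorial and symmetric h-monoidal, and its weak equivalences are stable under filtered colimits \cite[\S2]{PS}.
By \cite[Theorem 5.11]{PS}, every colored symmetric operad in such a category is admissible, that is, its algebras inherit weak equivalences and fibrations from the underlying objects.
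The restriction functor $\pi^*$ has a left adjoint and preserves both classes.
\end{proof}

\section{Free algebras}\label{s-free}

In this section we describe the components of $\cP_\infty$ as complexes of rational functions indexed by trees.
Fix $n\ge2$, put $I=\{1,\ldots,n\}$, and fix colors $c_i=(\gamma_i,\Delta_i)\in C$.
For $S\subset I$ write
$$\gamma_S=\sum_{i\in S}\gamma_i,\qquad\Delta_S=\sum_{i\in S}\Delta_i,\qquad e_S=\Delta_S-q(\gamma_S)-|S|+1.$$

A \emph{tree} is a set $\tau$ of subsets of $I$, called its vertices, such that $I\in\tau$, every vertex has at least two elements, and any two vertices are nested or disjoint.
The children of a vertex $S$ are the maximal proper subsets of $S$ that are vertices or singletons.
Let $\inp(S)\subset S$ be the set of maxima of the children.
For $S\ne I$, let $S^+$ be the parent of $S$.
Put
$$R_\tau=\bigotimes_{S\in\tau}R^\star_{\inp(S)}.$$
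For an element that is homogeneous in each factor, let $\nu_S$ be the sum of its degrees in the factors indexed by vertices contained in $S$.
We assign to it the color $(\gamma_I,\Delta_I-\nu_I-n+1)$.
Let $E_\tau\subset R_\tau$ be spanned by those elements for which $\nu_S\le e_S$ for all $S\in\tau$.

Suppose that $\tau\cup\{S\}$ is a tree with $S\notin\tau$.
Define $\iota_S\colon E_\tau\to E_{\tau\cup\{S\}}$ by expanding the factor at $S^+$ with respect to the subset $\inp(S)$ and its maximum, and discarding the terms with $\nu_S>e_S$.
Finitely many terms remain, and the other numbers $\nu_{S'}$ are unchanged.
Introduce anticommuting symbols $\epsilon_S$, and let $\epsilon_\tau$ be their product over the vertices of $\tau$, in some order.
We set
\begin{equation}\label{complexE}
E=\bigoplus_\tau\epsilon_\tau E_\tau,\qquad d=\sum_S\epsilon_S\,\iota_S,
\end{equation}
with $E_\tau$ in homological degree $n-1-|\tau|$.

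\begin{proposition}\label{trees}
For $n\ge2$ there is an isomorphism of complexes, compatible with the output color,
$$\bigoplus_{c\in C}\cP_\infty(c_1,\ldots,c_n;c)\cong\D\otimes E.$$
For $n=0$ and $n=1$ the left side is $\Lambda$ and $\D$, respectively, in degree $0$.
Moreover, $\cP=H_0(\cP_\infty)$.
\end{proposition}

\begin{proof}
The left side is the multilinear part of the free algebra on generators $u_1,\ldots,u_n$ of colors $c_1,\ldots,c_n$.
Lemma \ref{unit} holds equally for $q$-bounded algebras, so it suffices to describe free nonunital algebras.

Let $(V_j)_{j\in J}$ be $q$-bounded modules.
The functor of homogeneous operations from $(V_j)$ to a variable $q$-bounded module is corepresented by a module $T_J(V_j)$, given by the evident generators and multilinear relations.
It preserves colimits in each variable.
Nesting these functors along a tree gives a functor $T_\tau$.
The free $q$-bounded module on $A$ with symmetric operations $m_r$, $r\ge2$, subject to no further identity, is therefore
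$$A\oplus\bigoplus_{n\ge2}\Bigl(\bigoplus_\tau\epsilon_\tau T_\tau(A,\ldots,A)\Bigr)_{\Sigma_n}.$$
Here $\epsilon_S$ records the odd operation at the vertex $S$.
Identity \eqref{linfty} prescribes $[d,m_r]$ as a symmetric chiral operation, so it defines $d$ by induction on trees.
Associativity of composition gives $d^2=0$, as in the ordinary cobar construction.
The result is the suspension of the free nonunital algebra.

Now suppose that each $V_j=\D\otimes U_j$ is free.By Definition \ref{operation}, a homogeneous operation to $W$ is the same as a color-preserving linear map $\bigotimes_jU_j\otimes R_J^\star\to W$, where the source is colored as in Definition \ref{bound}.
Since $W$ vanishes outside $C$, we get
$$T_J(V_j)=\D\otimes\Bigl(\bigotimes_jU_j\otimes R_J^\star\Bigr)_C,$$
where the subscript denotes the part with colors in $C$.
This module is again free.
By induction on $\tau$, basing each vertex at its maximum, we obtain
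$$T_\tau(\D u_1,\ldots,\D u_n)=\D\otimes E_\tau.$$
Indeed, the output of the vertex $S$ has color $(\gamma_S,\Delta_S-\nu_S-|S|+1)$, which lies in $C$ exactly when $\nu_S\le e_S$.

With these base points every composite in \eqref{linfty} is given directly by \eqref{compose}.
Thus the differential preserves $1\otimes E$ and acts on it by \eqref{complexE}.
It is $\D$-linear, which proves the first claim.
The cases $n\le1$ are clear from the same description.
Finally, $\cP_\infty$ is concentrated in nonnegative degrees, and its positive part is the ideal generated by the $\ell_r$ with $r\ge3$.
Hence $\cP=H_0(\cP_\infty)$.
\end{proof}

\section{Homology of the operad}\label{s-homology}

In this section we identify $E$ with the Cousin complex of a line bundle on $\Mb=\Mb_{0,n+1}$.
We first recall the geometry, following Kapranov \cite{Ka} and De Concini and Procesi \cite{DP}.

Label the marked points $0,1,\ldots,n$.
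Put $\PP_S=\Proj R_S$, and let $M\subset\PP_I$ be the complement of the hyperplanes $z_i=z_j$.
Then $\Mb$ is the closure of $M$ in $\prod_{|S|\ge2}\PP_S$, and is also the iterated blow-up of $\PP_I$ along the diagonals.
It is smooth and projective of dimension $n-2$.
The boundary $\Mb\setminus M$ is a simple normal crossing divisor with components $D_S$, for $S\subsetneq I$ with $|S|\ge2$.
Sums of divisors below run over these $S$.
A set of components has nonempty intersection if and only if its indices form a tree together with $I$.

Let $\psi_i$ be the class of the $i$th cotangent line bundle $L_i$.
The bundle $L_0$ is the pullback of $\cO(1)$ from $\PP_I$, and its section $z_i-z_j$ has divisor $\sum_{S\ni i,j}D_S$.
For $1\le i\ne j\le n$ we have the standard relations
\begin{equation}\label{relations}
\psi_0=\sum_{S\ni i,j}D_S,\qquad\psi_0+\psi_i=\sum_{S\ni i}D_S,\qquad K_{\Mb}=-(n-1)\psi_0+\sum_S(|S|-2)D_S.
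\end{equation}

For a tree $\tau$, let $U_\tau\subset\Mb$ be the complement of the divisors $D_S$ with $S\notin\tau$.
We need coordinates on $U_\tau$.
The differences $z_a-z_{\max S}$, for $S\in\tau$ and $a\in\inp(S)\setminus\{\max S\}$, form a basis of the linear forms in $R_I$.
So multiplication identifies $R_\tau$ with a subring of $R_I^\star$.
Choose one such difference $t_S$ for each vertex, and put $x_S=t_S/t_{S^+}$ for $S\ne I$.
Let $B\subset R_\tau$ consist of the elements of degree zero in every factor.
The homogeneous component of $R_\tau$ with given numbers $\nu_S$ is
\begin{equation}\label{monomials}
B\cdot t_I^{\nu_I}\prod_{S\in\tau\setminus\{I\}}x_S^{\nu_S}.
\end{equation}
For $i\ne j$, let $S$ be the smallest vertex containing both, and let $a,b\in\inp(S)$ be the maxima of the children containing $i$ and $j$.
Then $z_i-z_j=(z_a-z_b)g_{ij}$, where $g_{ij}\in B[x]$ is congruent to $1$ modulo the ideal generated by the variables $x=(x_S)$.
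Put $g=\prod_{i<j}g_{ij}$.

The next lemma is a form of the charts of \cite{DP}.

\begin{lemma}\label{chart}
We have $U_\tau=\Spec B[x][g^{-1}]$, and $x_S$ is an equation of $D_S$ on $U_\tau$.
\end{lemma}

\begin{proof}
Let $Y=\Spec B[x][g^{-1}]$.
It contains $M$ as the locus where all $x_S$ are invertible.
The formula for the divisor of $z_i-z_j$ shows that the generators of $B[x][g^{-1}]$ have no poles on $U_\tau$, and that $x_S$ has divisor $D_S$ there.
This gives a morphism $U_\tau\to Y$ extending the identity of $M$.

Conversely, for any subset $S'\subset I$ with $|S'|\ge2$, the differences $z_i-z_j$ with $i,j\in S'$ are regular multiples of one of them on $Y$.
So all maps $M\to\PP_{S'}$ extend to $Y$, and we obtain $Y\to\Mb$.
The first morphism is a section of the second over $U_\tau$.
Since $Y$ is integral and separated, it identifies $U_\tau$ with its preimage in $Y$.
The complement of this preimage is a divisor contained in the union of the hypersurfaces $x_S=0$.
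Each of these is irreducible and meets $U_\tau$, so the complement is empty.
\end{proof}

\begin{theorem}\label{homology}
Let $\Delta_0\ge q(\gamma_I)$, and let $E(\Delta_0)$ be the part of $E$ of weight $\Delta_0$.
Then $H_j(E(\Delta_0))$ is dual to
\begin{equation}\label{cohomology}
H^j\Bigl(\Mb,\ \cO\Bigl(\sum_{i=0}^n\Delta_i\psi_i-\sum_Sq(\gamma_S)D_S\Bigr)\Bigr).
\end{equation}
\end{theorem}

\begin{proof}
The complex $E(\Delta_0)$ is the part of $E$ on which $\nu_I$ equals $m=\Delta_I-\Delta_0-n+1$.
The hypothesis on $\Delta_0$ says that $m\le e_I$.
Put
$$\cL=L_0^m\otimes\cO\Bigl(-\sum_S(e_S+1)D_S\Bigr).$$
Tensor $\cL$ with the two-term complexes $\cO(*D_S)\to\cO(*D_S)/\cO$ for all boundary components.
Each factor resolves $\cO$.
The equations of the components through a point are part of a regular system of parameters, so the tensor product is a resolution of $\cL$.
Its nonzero terms are indexed by trees:
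$$\cC_\tau=\cL\otimes\bigotimes_{S\in\tau\setminus\{I\}}\cO(*D_S)/\cO\otimes\bigotimes_{S\notin\tau}\cO(*D_S),$$
in cohomological degree $|\tau|-1$.
The differential is $\sum_S\epsilon_Sp_S$, where $p_S\colon\cC_\tau\to\cC_{\tau\cup\{S\}}$ is the projection.

The sheaf $\cC_\tau$ is the direct image of a quasicoherent sheaf on $U_\tau$, which is affine by Lemma \ref{chart}.
So it has no higher cohomology.
Its space of sections is the degree $m$ part of $R_I^\star$, divided by the sum over $S\in\tau\setminus\{I\}$ of the subspaces of functions of order greater than $e_S$ along $D_S$.
In the chart this is
$$t_I^m\,B[x^{\pm1}][g^{-1}]\Big/\sum_St_I^m\,x_S^{e_S+1}\,B[x]\bigl[x_{S'}^{-1}\mid S'\ne S\bigr][g^{-1}].$$
Every element of this quotient is killed by a power of the ideal $(x)$, and $g\equiv1$ modulo that ideal.
Hence the inversion of $g$ can be omitted.
By \eqref{monomials}, the inclusion $E_\tau\subset R_\tau\subset R_I^\star$ therefore induces an isomorphism
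$$E_\tau(\Delta_0)\cong\Gamma(\Mb,\cC_\tau).$$

We compare the differentials.
Let $\tau'=\tau\cup\{S\}$ be a tree and $f\in E_\tau(\Delta_0)$.
To express $p_S(f)$ as an element of $E_{\tau'}$, we expand $f$ in the coordinates of $U_{\tau'}$ and discard the terms that vanish in the quotient.
Write $s=\max S$, and take the sets $\inp(-)$ in $\tau'$.
The only denominators of $R_\tau$ that do not belong to $R_{\tau'}$ are $z_a-z_b$ with $a\in\inp(S)\setminus\{s\}$ and $b\in\inp(S^+)\setminus\{s\}$.
Their inverses are expanded in powers of $(z_a-z_s)/(z_s-z_b)$, which is $x_S$ times a unit of the coefficient ring $B$ of $\tau'$.
This is the expansion defining $\iota_S$, and the discarded terms are those with $\nu_S>e_S$.
Thus $p_S=\iota_S$.

Since $E_\tau$ has homological degree $(n-2)-(|\tau|-1)$, we conclude that
$$H_j(E(\Delta_0))\cong H^{n-2-j}(\Mb,\cL).$$
By Serre duality this is dual to $H^j(\Mb,K_{\Mb}\otimes\cL^{-1})$.
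By \eqref{relations}, the class of $K_{\Mb}\otimes\cL^{-1}$ is
\begin{align*}
-(m+n-1)\psi_0+\sum_S(|S|-1+e_S)D_S
&=(\Delta_0-\Delta_I)\psi_0+\sum_S\bigl(\Delta_S-q(\gamma_S)\bigr)D_S\\
&=\sum_{i=0}^n\Delta_i\psi_i-\sum_Sq(\gamma_S)D_S.\qedhere
\end{align*}
\end{proof}

\section{Rectification}\label{s-rectification}

We now apply the rectification criterion \cite[Theorem 7.5]{PS}.
For chain complexes over $k$ it states that a map $\pi$ of admissible colored operads induces a Quillen equivalence if and only if $\pi\circ A$ is a quasi-isomorphism for every cofibrant colored complex $A$, where $\circ$ is the substitution product.
This amounts to asking that all components of $\pi$ be quasi-isomorphisms.
Indeed, coinvariants of finite groups are exact, and each component is a direct summand of some $\pi\circ A$.

\begin{theorem}\label{rectification}
The adjunction of Theorem \ref{admissible} is a Quillen equivalence if and only if the groups \eqref{cohomology} vanish for all $j>0$, all $n\ge2$, all input colors in $C$, and all $\Delta_0\ge q(\gamma_I)$.
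\end{theorem}

\begin{proof}
By Proposition \ref{trees}, $\pi$ is a componentwise quasi-isomorphism if and only if $\D\otimes H_j(E)=0$ for all $j>0$ and all input colors.
Apply Theorem \ref{homology}.
\end{proof}

We call $q$ \emph{quadratic} if $b(\gamma,\gamma')=q(\gamma+\gamma')-q(\gamma)-q(\gamma')$ is biadditive.
This includes $q=0$.
We use the following theorem of Pandharipande \cite{Pa}: in characteristic zero,
\begin{equation}\label{vanishing}
H^j\bigl(\Mb_{0,n+1},L_0^{a_0}\otimes\cdots\otimes L_n^{a_n}\bigr)=0\qquad\text{for $j>0$ and $a_0,\ldots,a_n\ge0$.}
\end{equation}

\begin{corollary}\label{quadratic}
If $q$ is quadratic, the adjunction of Theorem \ref{admissible} is a Quillen equivalence.
In particular, every $q$-bounded homotopy chiral algebra $V$ admits natural quasi-isomorphisms
$$V\longleftarrow Q\longrightarrow\pi^*\pi_*Q,$$
where $Q$ is a cofibrant replacement of $V$ and the right-hand term is strict.
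\end{corollary}

\begin{proof}
We have $q(\gamma_S)=\sum_{i\in S}q(\gamma_i)+\sum_{i<j\in S}b(\gamma_i,\gamma_j)$.
Put $\gamma_0=\gamma_I$.
By \eqref{relations},
$$\sum_Sq(\gamma_S)D_S=\sum_{i=1}^nq(\gamma_i)(\psi_0+\psi_i)+\sum_{i<j}b(\gamma_i,\gamma_j)\psi_0=\sum_{i=0}^nq(\gamma_i)\psi_i.$$
So the line bundle in \eqref{cohomology} is $\bigotimes_{i=0}^nL_i^{\Delta_i-q(\gamma_i)}$.
All exponents are nonnegative, and \eqref{vanishing} applies.
The last statement follows because every algebra is fibrant.
\end{proof}

The bound $0$ in Theorem \ref{intro-positive} cannot be replaced by any negative constant.

\begin{example}
Let $\Gamma=0$, $\Lambda=k$, and $q=w<0$.
Take four inputs of weight $w$, so that $e_S=(|S|-1)(w-1)$.
With $z_{ij}=z_i-z_j$, put
$$f=(z_{12}z_{23}z_{34})^{w}\,(z_{13}z_{14}z_{24})^{-1}.$$
Its degree is $e_I=3w-3$.
Its order is at least $w$ along each diagonal with $|S|=2$, and at least $2w-1$ along each diagonal with $|S|=3$.
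Hence all $\iota_S(f)$ vanish, and $f$ is a nonzero cycle in the top degree $2$ of $E$.
So the adjunction is not a Quillen equivalence.

Concretely, the free $\cP_\infty$-algebra on four generators of weight $w$ and degree $0$ has nonzero $H_2$.
It is cofibrant, and any map from it to a strict algebra factors through a complex concentrated in degree $0$.
It therefore has no strict model with weights at least $w$.
By Corollary \ref{below}, it does have a strict model once this restriction is dropped.
\end{example}

\section{Failure of rectification}\label{s-failure}

In this section no gradings by charge or weight are imposed.
We define a property of homology classes that is invariant under equivalence and holds in every strict algebra, and then give an algebra in which it fails.
The construction uses polynomials divisible by a power of the discriminant, which are familiar from the functional models of Feigin and Stoyanovsky \cite{FS}.

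Let $V$ be a nonunital homotopy vertex algebra with suspension $A$.
Let $G_I$ be the complex of linear maps $R_I\to A$ that vanish in large degrees, with base points identified by \eqref{rebase}.
Expansion carries $R_I$ isomorphically onto $R_{I/S}\otimes R_S$.
So Definition \ref{operation} and formula \eqref{compose} make sense with $R_I$ in place of $R_I^\star$.
This gives the $*$-operations of \cite[\S2.2]{BD}, and restriction from $R_I^\star$ to $R_I$ respects composition.
In these terms, $G_I$ is the complex of $*$-operations from $I$ copies of $k[\partial]$ to $A$.

Consequently $\prod_{n\ge1}G_n^{\Sigma_n}$ is the suspension of an ordinary $L_\infty$-algebra, with operations
$$m_r(\xi^1,\ldots,\xi^r)_I=\sum_{I=S_1\sqcup\cdots\sqcup S_r}m_r\circ(\xi^1_{S_1},\ldots,\xi^r_{S_r}),$$
where the sum runs over ordered partitions into nonempty subsets.
The same formula, with $F_r$ in place of $m_r$, makes this construction functorial for $L_\infty$-morphisms.

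Fix $N\ge0$ and put $\delta_I=\prod_{i<j}(z_i-z_j)$.
Let $K_I\subset G_I$ consist of the maps that vanish on $\delta_I^NR_I$.
By \eqref{rebase}, this condition does not depend on the base point.
Since $\delta_S$ divides $\delta_I$, any of the above composites lies in $K_I$ as soon as one of its arguments lies in some $K_S$.
Thus the operations, and the induced $L_\infty$-morphisms, descend to
$$\fg_N(V)=\prod_{n\ge1}(G_n/K_n)^{\Sigma_n}.$$
This algebra is complete for the filtration by $n$, and its component with $n=1$ is $A$.

\begin{definition}
A class in $H_0(A)$ is \emph{$N$-local} if it is represented by the first component $\xi_1$ of a Maurer--Cartan element of $\fg_N(V)$, that is, of an element $\xi$ of degree $0$ satisfying $\sum_{r\ge1}m_r(\xi,\ldots,\xi)/r!=0$.
\end{definition}

\begin{lemma}\label{local}
An $L_\infty$-quasi-isomorphism induces a bijection between the sets of $N$-local classes.
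In a strict algebra, every class in $H_0(A)$ is $N$-local for some $N$.
\end{lemma}

\begin{proof}
As a complex, $G_n/K_n$ is the tensor product of $A$ with the graded dual of $\delta_n^NR_n$.
So an $L_\infty$-quasi-isomorphism induces a filtered $L_\infty$-morphism between the algebras $\fg_N$ whose linear term is a quasi-isomorphism on every stage of the filtration.
By Dolgushev and Rogers \cite[Theorem 1.1]{DR}, such a morphism induces a bijection on homotopy classes of Maurer--Cartan elements.
It sends $\xi_1$ to $F_1(\xi_1)$.
The homology class of $\xi_1$ depends only on the homotopy class of $\xi$, as one sees by projecting to the abelian quotient $A$.
This proves the first claim.

If $V$ is strict and $a\in A$ is a cycle of degree $0$, the vanishing property gives an $N$ such that $m_2(a,a;-)$ is zero on $\delta_2^NR_2$.
Then $\xi=(a,0,0,\ldots)$ is a Maurer--Cartan element.
\end{proof}

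\begin{theorem}\label{counterexample}
For every $\Lambda$ there is a homotopy chiral algebra that is not equivalent to a strict one, even if units are ignored.
For $\Lambda=k$ it can be chosen graded by conformal weight, with finite-dimensional weight spaces.
\end{theorem}

\begin{proof}
Choose even integers $N_n\ge0$ tending to infinity.
For $n\ge2$, choose a linear form $\phi_n\colon R_n^\star\to k$ that is supported in a single degree and satisfies $\phi_n(\delta_n^{N_n})=1$.
Since $\delta_n^{N_n}$ is symmetric, we may average and assume that $\phi_n$ is $\Sigma_n$-invariant.
Let $V$ have suspension
$$A=\D a\oplus\bigoplus_{n\ge2}\Lambda b_n,$$
with zero differential.
Here $\D a$ is free on a generator of degree $0$, and $b_n$ has degree $-1$ and satisfies $\partial b_n=0$.
Let $m_n$ vanish whenever an input lies in some $\Lambda b_r$, and set
$$m_n(a,\ldots,a;f)=\phi_n(f)\,b_n.$$
This defines a chiral operation because $\D a$ is free.
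It is symmetric because $\phi_n$ is invariant and the terms of \eqref{rebase} with $m>0$ vanish on $(a,\ldots,a)$.
All composites of the $m_n$ are zero, so \eqref{linfty} holds.
Let $V^+$ be the unital algebra of Lemma \ref{unit}.

Suppose that $V^+$ is equivalent to a strict algebra.
Forget the action of $\Lambda$, so that the zigzag becomes one of homotopy vertex algebras.
By Lemma \ref{local}, there are an $N$ and a Maurer--Cartan element $\xi\in\fg_N(V^+)$ with $\xi_1=a$.
For degree reasons all components of $\xi$ take values in $\D a$, so $m_r(\xi,\ldots,\xi)$ takes values in $\Lambda b_r$.
Consider the $n$th component of the Maurer--Cartan equation and project it to $\Lambda b_n$.
Only $r=n$ contributes, and only through partitions into singletons.
The equation thus says that $m_n(a,\ldots,a;-)$ vanishes on $\delta_n^NR_n$.
This is false once $N_n\ge N$.

For $\Lambda=k$, give $a$ weight $0$ and $b_n$ weight $-N_n\binom n2-n+1$.
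Then all operations are homogeneous and the weight spaces are finite-dimensional.
\end{proof}

\begin{remark}
Give $a$ charge $1$ and $b_n$ charge $n$.
The sequence $N_n$ may grow arbitrarily slowly, and finitely many $b_n$ may be omitted.
Hence, for any $q\colon\N\to\Z$ with $q(0),q(1)\le0$ and $q(n)/n^2\to-\infty$, the example can be made $q$-bounded.
The quadratic rate of growth in Corollary \ref{quadratic} is therefore optimal.
\end{remark}

\section{Applications}\label{s-applications}

\subsection{Uniform locality}

We first use Corollary \ref{quadratic} to rectify algebras that have no grading by weight.
A \emph{monomial} in elements $u_1,\ldots,u_n$ is an expression obtained by nesting the operations $\ell_r(-;f)$, with $f$ homogeneous, so that each $u_i$ is used once.
Its \emph{order} is the sum of the numbers $\deg f+r-1$ over the operations occurring in it.
For example, $u_{(m)}v$ has order $m+1$.

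\begin{definition}\label{uniform}
A homotopy chiral algebra $V$ is \emph{uniformly local} if it is generated by subcomplexes of vector spaces $U_x\subset V$, $x\in J$, for which there is a symmetric function $N\colon J\times J\to\N$ with the following property.
For all $n\ge2$ and $u_i\in U_{x_i}$, every monomial in $u_1,\ldots,u_n$ of order greater than $\sum_{i<j}N(x_i,x_j)$ is zero.
\end{definition}

The next lemma is the quantitative form of Dong's lemma; compare \cite{Ro}.

\begin{lemma}\label{dong}
Every strict algebra is uniformly local.
\end{lemma}

\begin{proof}
Let the $U_x$ be all finite-dimensional subcomplexes.
Choose a symmetric $N$ such that $u_{(m)}v=0$ for $u\in U_x$, $v\in U_y$, and $m\ge N(x,y)$.
Put $Y(u,z)=\sum_mu_{(m)}z^{-m-1}$ and $N_{ij}=N(x_i,x_j)$.
By locality of the fields, any factor $Y(u_i,z_i)$ of
$$\prod_{i<j}(z_i-z_j)^{N_{ij}}\;Y(u_1,z_1)\cdots Y(u_n,z_n)\one$$
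can be moved next to $\one$, up to sign.
So this series has no negative powers of any variable.
Divide by the first product in $V((z_1))\cdots((z_n))$ and set $z_n=0$.
We find that $Y(u_1,z_1)\cdots Y(u_{n-1},z_{n-1})u_n$ has no terms of total degree less than $-\sum N_{ij}$.
This is the required vanishing for monomials bracketed from the right.
By the Borcherds identity, every monomial is a linear combination of such monomials of the same order, in some ordering of the same elements.
\end{proof}

\begin{theorem}\label{criterion}
If $V$ is uniformly local, there are quasi-isomorphisms $V\leftarrow Q\to B$ of homotopy chiral algebras with $B$ strict.
Consequently, a homotopy chiral algebra is equivalent to a strict one if and only if it is equivalent to a uniformly local one.
\end{theorem}

\begin{proof}
We use a Rees construction.
Let $\Gamma$ be the free commutative monoid on $J$, and put
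$$q(x_1+\cdots+x_n)=-\sum_{i<j}N(x_i,x_j).$$
This function is quadratic, and $q(\gamma+\gamma')\le q(\gamma)$.
Let $\widetilde\Lambda=\Lambda[s,t_x\mid x\in J]$, where $\Lambda$ has degree $(0,0)$, $s$ has degree $(0,1)$, and $t_x$ has degree $(x,0)$.
Give it the $k[s,t_x]$-linear derivation sending $g\in\Lambda$ to $sg'$.
These data satisfy Definition \ref{bound}.
Let $\widetilde\D$ be the corresponding algebra of differential operators.

Equip $V\otimes k[s^{\pm1},t_x^{\pm1}]$ with the $k[s^{\pm1},t_x^{\pm1}]$-multilinear operations determined by
$$\widetilde\partial=s\,\partial,\qquad\widetilde\ell_r(v;f)=s^{-\deg f-r+1}\,\ell_r(v;f)\qquad(v\in V^{\otimes r}).$$
The formulas of \S\ref{s-operations} are homogeneous for this rescaling, so we obtain a homotopy chiral algebra over $\widetilde\Lambda$ with homogeneous operations.
Let $\widetilde V$ be the subalgebra generated by the subcomplexes $U_xt_x$.
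By Definition \ref{operation}, the unit axioms, and \eqref{linfty}, it is spanned by $\widetilde\D$-multiples of $\one$ and of monomials in the generators.
A monomial of order $p$ in $u_1t_{x_1},\ldots,u_nt_{x_n}$ has color $(x_1+\cdots+x_n,-p)$.
Uniform locality says that it vanishes unless this color lies in $C$.
So $\widetilde V$ is $q$-bounded, and Corollary \ref{quadratic} provides quasi-isomorphisms
$$\widetilde V\longleftarrow\widetilde Q\longrightarrow\widetilde B$$
with $\widetilde B$ strict.

Now set $s=1$ and $t_x=1$ for all $x$.
On graded modules this functor is exact, since it can be computed by inverting $s$ and the $t_x$ and taking the component of degree $(0,0)$.
It sends $q$-bounded algebras to homotopy chiral algebras over $\Lambda$, and strict algebras to strict ones.
It sends $\widetilde V$ to the subalgebra of $V$ generated by the $U_x$, which is $V$.
This proves the first statement.
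The second follows from the first and Lemma \ref{dong}.
\end{proof}

\begin{corollary}\label{below}
Every homotopy vertex algebra graded by integral conformal weights that are bounded below is quasi-isomorphic to a dg vertex algebra.
\end{corollary}

\begin{proof}
Suppose that the weights are at least $w$.
Take the weight spaces as the subcomplexes $U_\Delta$.
A monomial of order $p$ in elements of weights $\Delta_i$ has weight $\sum\Delta_i-p$, so it vanishes for $p>\sum\Delta_i-w$.
Thus $N(\Delta,\Delta')=|\Delta|+|\Delta'|+|w|$ satisfies Definition \ref{uniform}.
\end{proof}

\subsection{Operations of strict vertex algebras}

The case $j=0$ of Theorem \ref{homology} also describes the strict operad.

\begin{corollary}
Consider the free vertex algebra with nonnegative weights on generators of weights $\Delta_1,\ldots,\Delta_n$, where $n\ge2$.
Its multilinear part is a free $k[\partial]$-module, whose space of generators in weight $\Delta_0\ge0$ is dual to
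$$H^0\bigl(\Mb_{0,n+1},L_0^{\Delta_0}\otimes\cdots\otimes L_n^{\Delta_n}\bigr).$$
\end{corollary}

\begin{proof}
By Proposition \ref{trees} the multilinear part is $k[\partial]\otimes H_0(E)$.
Apply Theorem \ref{homology} with $q=0$.
\end{proof}

For $n=3$ we have $\Mb_{0,4}=\PP^1$ and $L_i=\cO(1)$, so there are $1+\Delta_0+\Delta_1+\Delta_2+\Delta_3$ generators.
When all weights are zero there is just one, which expresses that the weight zero part is a commutative associative algebra.
For inputs $u,v,w$ of weight $1$ and output of weight $1$ there are five: two iterated brackets such as $u_{(0)}v_{(0)}w$, and three products such as $(u_{(1)}v)_{(-1)}w$.

\end{document}
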